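\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbf H}
\newcommand{\Ls}{\Lambda_{\mathrm{std}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmi}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Infinitely many closed sub-riemannian geodesics]{The energy filtration of horizontal loop spaces and infinitely many closed sub-riemannian geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lerario and Mondino proved that every compact contact sub-riemannian manifold has a closed geodesic. We study how many there are.

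In the first part we consider an arbitrary bracket-generating distribution on a simply connected rational homology sphere of odd dimension, and we filter its horizontal loop space by the square root of the energy. We show that a cycle which bounds can be filled at an additive cost that depends neither on its degree nor on its level.

In the second part we combine this estimate with a Smith inequality for iterated loops and with the symmetry given by reversing a loop. We prove that every compact contact sub-riemannian manifold of dimension at least five with finite fundamental group has \emph{infinitely many} geometrically distinct closed geodesics. The contact structure and the metric are arbitrary: we assume no non-degeneracy, and nothing about the Reeb flow.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The horizontal loop space}
Let $M$ be a compact connected manifold of dimension $n$, with a bracket-generating distribution $\Delta\subset TM$ and a scalar product on $\Delta$. We denote by $\Ls$ the space of $W^{1,2}$ maps $S^1=\R/\Z\to M$, and by $\Lambda\subset\Ls$ the subspace of \emph{horizontal} loops, those tangent to $\Delta$ almost everywhere. We identify $M$ with the set of constant loops, and we put
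\[
J(\gamma)=\frac12\int_0^1|\dot\gamma|^2dt,\qquad L(\gamma)=\sqrt{2J(\gamma)},\qquad \Lambda^s=\{\gamma\in\Lambda\,|\,L(\gamma)<s\}.
\]
A \emph{closed geodesic} is a non-constant horizontal loop of constant speed which locally minimizes length. Its iterates $\gamma^k(t)=\gamma(kt)$, its rotations and its reverse are closed geodesics too. For this reason two closed geodesics are called \emph{geometrically distinct} only when their images differ.

Lerario and Mondino \cite{LM} proved that the inclusion $\Lambda\hookrightarrow\Ls$ is a homotopy equivalence. They deduced that there is at least one closed geodesic when $\Delta$ is a contact distribution, and they proposed the multiplicity of closed geodesics as a problem for future work. Our purpose is to prove that there are infinitely many when $\Delta$ is contact, $n\ge5$ and $\pi_1(M)$ is finite.

\subsection{Homology of the sublevel sets}
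The hard case is that of a rational homology sphere. There the Betti numbers of $\Lambda$ are bounded, so they could be accounted for by the iterates of finitely many geodesics. One has to know more precisely how the homology of $\Lambda^s$ approximates that of $\Lambda$. Our first result gives this information for every bracket-generating distribution, with or without abnormal curves.

\begin{thmi}[Uniform filling and resonance]
Let $M$ be a compact, simply connected sub-riemannian manifold of odd dimension $n\ge3$ with the rational homology of a sphere. For all but finitely many primes $p$ there are $\beta,\kappa>0$ such that, with coefficients in $\mathbb F_p$:
\begin{enumerate}
\item every cycle in $\Lambda^s$ which bounds in $\Lambda$ bounds in $\Lambda^{s+\beta}$;
\item the level at which a non-zero class in $H_j(\Lambda)$ first appears differs from $\kappa j/(n-1)$ by an amount bounded independently of $j$.
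\end{enumerate}
\end{thmi}

\begin{remark}
For riemannian spheres, (2) is the resonance theorem of Hingston and Rademacher \cite{HR}. Statement (1) was proved with coefficients in $\mathbb F_2$ in \cite{OA}, and for compact rank one symmetric spaces in \cite{CDZ}. We follow the strategy of \cite{OA}: a cut lowers the degree, a loop product restores it, and resonance balances the two costs. The operations are horizontal versions of those of Chas--Sullivan \cite{CS} and Goresky--Hingston \cite{GH}.
\end{remark}

\subsection{The calculus of variations and iteration}
In the contact case $\Lambda$ is singular only along the constant loops. We deal with these singularities through a global family of contact vector fields modelled on the Heisenberg dilations. It gives an equivariant contraction of the short loops and a short proof of the Palais--Smale property. After this, Morse theory on $\Lambda$ can be made equivariant under rotation and reversal.

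Suppose that there are only finitely many closed geodesics. We compare the chains of $\Lambda^s$ with the chains of $\Lambda$ truncated at the degree predicted by resonance, and we let $\rho(s)$ be the dimension of the discrepancy. Uniform filling shows that $\rho$ is bounded. Smith theory for the $p$-fold iteration, with $p$ a large prime, shows that $\rho(s)\le\rho(ps)$. Hence equality holds on arbitrarily long intervals, and on them the circle-equivariant Morse relations become identities. Closed geodesics contribute to these identities in pairs, one for each orientation. The topology of $\Lambda$ contributes a single class every $n-1$ degrees. For $n\ge5$ the two contributions disagree modulo two.

\begin{remark}
Playing a Smith inequality against a uniform filling bound is an idea of Shelukhin \cite{Sh}. The propagation of a maximum to long intervals appears in \cite{CGG} and in \cite{OA}. The argument of \cite{OA,CDZ} uses the prime $2$ and reflection-equivariant cohomology. Ours uses large primes and a parity count, so it needs only the rational homology of $M$. This matters in contact geometry, where rational homology spheres with torsion are common.
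\end{remark}

\subsection{Closed sub-riemannian geodesics}
The following is the main result of the paper.

\begin{thmi}[Infinitely many closed geodesics in contact manifolds]
Every compact contact sub-riemannian manifold of dimension at least five with finite fundamental group has infinitely many geometrically distinct closed geodesics.
\end{thmi}

It applies, for instance, to every metric on every contact structure on the spheres $S^5,S^7,\dots$, on their finite quotients, and on simply connected Brieskorn manifolds.

For general contact metrics in these dimensions we know of no earlier result giving more than the one geodesic of \cite{LM}. In dimension three, Colin de Verdi\`ere \cite{CdV} found infinitely many closed geodesics spiraling around any non-degenerate closed Reeb orbit. In higher dimensions the existence of a closed Reeb orbit is the Weinstein conjecture, which we do not use.

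The riemannian problem has a long history. Gromoll--Meyer \cite{GM2} and Vigu\'e-Poirrier--Sullivan \cite{VS} settled it for simply connected manifolds whose rational cohomology needs two generators. The two-sphere is due to Bangert and Franks \cite{Ba,Fr}. The higher spheres and the projective spaces are treated in the recent preprints \cite{OA,CDZ}. These theorems cannot be transferred by riemannian approximation, because the approximating geodesics may merge or become arbitrarily long in the limit.

We also adapt an argument of Bangert and Hingston \cite{BH} to infinite fundamental groups.

\begin{thmi}[Infinite fundamental groups]
A compact contact sub-riemannian manifold $M$ has infinitely many geometrically distinct closed geodesics if $\pi_1(M)$ contains $\Z$ with finite index, or if $\pi_1(M)$ is not the union of the conjugates of finitely many cyclic subgroups.
\end{thmi}

\begin{remark}
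Two contact cases are not covered here. One is that of three-manifolds with finite fundamental group, where our parity count gives no contradiction. The other is that of groups which are not virtually cyclic but are covered by the conjugates of finitely many cyclic subgroups. Such groups are a classical obstacle in the riemannian problem as well.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:general} applies to all bracket-generating distributions. The operations on horizontal loops are built in Section \ref{sec:operations}, and uniform filling and resonance are proved in Theorem \ref{thm:filling}. Section \ref{sec:contact} treats the contact case. The Palais--Smale property is Theorem \ref{thm:PS}, the Smith inequality is Theorem \ref{thm:smith}, and the main result is Theorem \ref{thm:main}. Infinite fundamental groups are the subject of Theorem \ref{thm:infinite}.

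\section{General theory}\label{sec:general}

We extend the scalar product on $\Delta$ to a riemannian metric on $M$. Homology has coefficients in a field $\K$ unless we say otherwise, and $|x|$ is the degree of a class $x$. Note that $\Lambda^s=\emptyset$ for $s\le0$. We fix $\eps>0$, and $O(\eps)$ denotes an absolute constant times $\eps$.

\subsection{Concatenation and short horizontal paths}\label{sec:concat}
For a horizontal path $c:[0,1]\to M$ put $L(c)=\|\dot c\|_{L^2}$. Let $c_1,\dots,c_m$ be consecutive horizontal paths, and run $c_i$ affinely during a time $t_i$, with $\sum t_i=1$. The resulting path satisfies
\be\label{eq:timing}
L^2=\sum_i\frac{L(c_i)^2}{t_i}\ \ge\ \Big(\sum_iL(c_i)\Big)^2 .
\ee
We write $c_1*\dots*c_m$ for the path obtained with $t_i$ proportional to $L(c_i)+\eps$. It has $L\le\sum L(c_i)+m\eps$.

The expression for $L^2$ in \eqref{eq:timing} is convex in the $t_i$. So moving the times linearly from any choice to the preferred one raises $L$ by at most $m\eps$. In particular one can change brackets, and insert or delete constant paths, by canonical homotopies of cost $O(\eps)$. We call these \emph{changes of timing}.

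\begin{lemma}\label{lem:sigma}
There is a continuous map $\sigma$ from a neighborhood of the diagonal in $M\times M$ to the space of horizontal $W^{1,2}$ paths such that $\sigma(x,y)$ joins $x$ to $y$ and $\sigma(x,x)$ is constant.
\end{lemma}

\begin{proof}
By \cite[Propositions 2 and 3]{BL}, recalled in \cite[Propositions 5 and 6]{LM}, every point has a neighborhood $W$ such that a map with these properties exists on $W\times W$. Take a finite cover by such sets $W_i$, with maps $\sigma_i$, and a subordinate partition of unity $\chi_i$. For $y$ close to $x$ put
\[
y_i=\exp_x\big((\chi_1+\dots+\chi_i)(x)\exp_x^{-1}y\big),\qquad y_0=x.
\]
Let $\sigma(x,y)$ run through the paths $\sigma_i(y_{i-1},y_i)$ in equal times, the $i$-th path being constant when $\chi_i(x)=0$.
\end{proof}

We always restrict $\sigma$ to a neighborhood of the diagonal on which $L(\sigma)<\eps$.

\subsection{Joining and cutting loops}\label{sec:operations}
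Assume that $M$ is oriented and that $n$ is odd. Let $\tau\in H^n(M\times M,M\times M\setminus\mathrm{diag})$ be the Thom class. Let $h:X\to M\times M$ be continuous, let $U$ be an open neighborhood of $h^{-1}(\mathrm{diag})$, and let $A\subset X$ be disjoint from $h^{-1}(\mathrm{diag})$. Excision and the cap product with $h^*\tau$ give a map
\[
h^!:H_j(X,A)\to H_{j-n}(U).
\]
These maps are natural in $X$, compatible with shrinking $U$, and additive when $U$ is a disjoint union of open sets. The composition of two of them is the cap product with the cup product of the two Thom classes, so they commute up to sign.

\emph{Joining.} Let $e(\gamma_1,\gamma_2)=(x_1,x_2)$ be the pair of base points of two loops. When $x_1$ is close to $x_2$ we put
\[
\mu(\gamma_1,\gamma_2)=\gamma_1*\sigma(x_1,x_2)*\gamma_2*\sigma(x_2,x_1).
\]
For $x\in H_*(\Lambda^s)$ and $y\in H_*(\Lambda^t)$ we define
\[
x\bullet y=\mu_*e^!(x\times y)\in H_{|x|+|y|-n}(\Lambda^{s+t+O(\eps)}).
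\]

\emph{Cutting.} Since $n$ is odd, $M$ has a vector field without zeros. Let $f:M\to M$ be its flow for a time so short that $f$ has no fixed points and the graph of $f$ lies well inside the domain of $\sigma$. Define
\[
h:\Lambda^s\times[0,1]\to M\times M,\qquad h(\gamma,\theta)=\big(f(\gamma(0)),\gamma(\theta)\big).
\]
The set $h^{-1}(\mathrm{diag})$ does not meet $\theta=0,1$. Near this set we can cut $\gamma$ into two loops based at $\gamma(0)$:
\[
\gamma'=\gamma|_{[0,\theta]}*\sigma(\gamma(\theta),\gamma(0)),\qquad
\gamma''=\sigma(\gamma(0),\gamma(\theta))*\gamma|_{[\theta,1]} .
\]
Here restrictions are rescaled to $[0,1]$. Put $\Pi^\ell=\{(\gamma_1,\gamma_2)\in\Lambda\times\Lambda\,|\,L(\gamma_1)+L(\gamma_2)<\ell\}$. By \eqref{eq:timing} the pair $(\gamma',\gamma'')$ lies in $\Pi^{s+O(\eps)}$. We define
\[
\vee x=(\gamma',\gamma'')_*\,h^!(x\times[0,1])\in H_{|x|+1-n}(\Pi^{s+O(\eps)}).
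\]

Now let $r\in\R$ and $\omega\in H^i(\Lambda,\Lambda^r)$. The open sets $\{L(\gamma_1)<r\}$ and $\{L(\gamma_1)>r-\eps\}$ cover $\Pi^\ell$. Hence the cap product with $\omega$, pulled back from the first loop, takes values in the homology of the second set. On that set $L(\gamma_2)<\ell-r+\eps$. Capping $\vee x$ in this way and projecting to the second loop, we obtain
\[
D_\omega:H_j(\Lambda^s)\to H_{j+1-n-i}(\Lambda^{s-r+O(\eps)}).
\]

Both operations commute with the inclusions of sublevels, so they also act on $H_*(\Lambda)$. There $D_\omega$ depends only on the image of $\omega$ in $H^*(\Lambda)$. The product with $x\in H_*(\Lambda^s)$ also maps $H_*(\Lambda,\Lambda^{r-s-O(\eps)})$ to $H_*(\Lambda,\Lambda^r)$. By transposition we define
\[
\omega/x\in H^{i+n-|x|}(\Lambda,\Lambda^{r-s-O(\eps)}),\qquad \langle\omega/x,z\rangle=\langle\omega,x\bullet z\rangle .
\]

Part (2) of the next proposition is a filtered form of Sullivan's relation \cite{Su}.

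\begin{prop}\label{prop:leibniz}
Let $x\in H_*(\Lambda^s)$, $y\in H_*(\Lambda^t)$ and $\omega\in H^*(\Lambda,\Lambda^r)$. Then:
\begin{enumerate}
\item $x\bullet y=\pm y\bullet x$ in $\Lambda^{s+t+O(\eps)}$, and $[M]\bullet y=\pm y$ in $\Lambda^{t+O(\eps)}$;
\item $D_\omega(x\bullet y)=\pm(D_\omega x)\bullet y\pm D_{\omega/x}\,y$ in $\Lambda^{s+t-r+O(\eps)}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The loop $\mu(\gamma_2,\gamma_1)$ is a rotation of $\mu(\gamma_1,\gamma_2)$ by an angle depending continuously on the pair, and rotations preserve $L$. The class $e^!([M]\times y)$ is, up to sign, the image of $y$ under $\gamma\mapsto(\gamma(0),\gamma)$. The loop $\mu(\gamma(0),\gamma)$ differs from $\gamma$ by a change of timing.

(2) By naturality, $\vee(x\bullet y)$ is obtained from $x\times y\times[0,1]$ by capping with the Thom classes of the two conditions
\[
x_1=x_2,\qquad \mu(\gamma_1,\gamma_2)(\theta)=f(x_1),
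\]
and then cutting $\mu(\gamma_1,\gamma_2)$ at $\theta$. Shrink the neighborhood of $\{x_1=x_2\}$ until the two paths $\sigma$ occurring in $\mu$ stay away from $f(x_1)$. The second condition then defines two separated sets, according to whether $\theta$ falls in $\gamma_1$ or in $\gamma_2$. On each of them we replace $\theta$ by the time along that loop.

On the first set the condition is $\gamma_1(\theta)=f(x_1)$. Up to a change of timing, the cut produces the pair $(\gamma_1',\mu(\gamma_1'',\gamma_2))$.

On the second set put $z=\gamma_2(\theta)$ and $w=x_1$. The condition is $z=f(w)$. Up to a change of timing, the cut produces the two loops
\[
\gamma_1*\sigma(x_1,x_2)*\gamma_2|_{[0,\theta]}*\sigma(z,w)*\sigma(w,x_1),\qquad
\sigma(w,z)*\gamma_2|_{[\theta,1]}*\sigma(x_2,w).
\]
Slide $w$ from $x_1$ to $x_2$ along the short riemannian geodesic. The set on which both conditions hold does not move, so the product of the two Thom classes does not change. At the end the condition is $\gamma_2(\theta)=f(x_2)$, and the pair is $(\mu(\gamma_1,\gamma_2'),\gamma_2'')$.

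By Section \ref{sec:concat}, these homotopies raise the value of $L$ on either loop by at most $O(\eps)$. So they take place in $\Pi^{s+t+O(\eps)}$. Thus, up to signs, $\vee(x\bullet y)$ is the sum of two classes. The first comes from $\vee x\times y$ by joining the last two loops, and the second from $x\times\vee y$ by joining the first two.

Now cap with $\omega$ on the first loop. The first class gives $\pm(D_\omega x)\bullet y$. In the second, $x\times\vee y$ is capped with $e^*\tau\cup\mu^*\omega$. This is a cohomology class of $\Lambda^s\times(\Lambda,\Lambda^{r-s-O(\eps)})$, and its slant product with $x$ is $\pm\omega/x$. So the second class gives $\pm D_{\omega/x}y$.
\end{proof}

\subsection{The loop space of a rational homology sphere}\label{sec:sphere}
Recall that a \emph{mixed complex} is a chain complex $(C,\partial)$ with an operator $B$ of degree $+1$ such that $B^2=\partial B+B\partial=0$. All our complexes are bounded below. We denote by $\HH(C)$ the cohomology of $\operatorname{Hom}(C,\K)[u]$ with differential $\partial^*+uB^*$, where $|u|=2$. The normalized chains of an $S^1$-space $X$ form a mixed complex, and $\HH(C_*(X))=H^*_{S^1}(X)$; see \cite{Jo}. There is a Gysin sequence
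\[
\cdots\to\HH^{j-2}(C)\xrightarrow{\,u\,}\HH^j(C)\to H^j(C)\to\HH^{j-1}(C)\to\cdots .
\]
If $H_*(C)$ is finite-dimensional, then $\HH(C)$ is a finitely generated $\K[u]$-module. By the Gysin sequence, $\dim H_*(C)$ equals its rank plus twice the number of its cyclic torsion summands. Therefore
\be\label{eq:rank}
\rk\HH(C)\le\dim H_*(C),\quad\text{with equality if and only if $\HH(C)$ is free.}
\ee
In the free case the Poincar\'e series of $\HH(C)$ is $P(q)/(1-q^2)$, where $P$ is the Poincar\'e polynomial of $H_*(C)$.

For the rest of Section \ref{sec:general}, $M$ is a simply connected rational homology sphere of odd dimension $n\ge3$. By the rational Hurewicz theorem there is a map $\varphi:S^n\to M$ of degree $d\ne0$. We take $\K=\mathbb F_p$, with $p$ not dividing $2d$.

\begin{prop}\label{prop:sphere}
The mixed complex $C_*(\Lambda)$ is quasi-isomorphic to a sum $\bigoplus_{k\ge0}\mathcal P_k$. The homology of $\mathcal P_0$ has one generator $a_0$, of degree $0$. For $k\ge1$ the homology of $\mathcal P_k$ has a basis $a_k,b_k$ with
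\[
|a_k|=k(n-1),\qquad |b_k|=k(n-1)+1,\qquad Ba_k=k\,b_k .
\]
Moreover there is a class $\Theta\in H_{2n-1}(\Lambda;\Z)$ such that the map $(\gamma,\theta)\mapsto(\gamma(0),\gamma(\theta))$ sends $\Theta\times[S^1]$ to $\pm2d^2[M\times M]$.
\end{prop}

\begin{proof}
The inclusion $\Lambda\hookrightarrow\Ls$ is equivariant, and it is a homotopy equivalence by \cite[Theorem 10]{LM}. By Poincar\'e duality $\varphi$ is an isomorphism on homology with coefficients in $\K$. As both spaces are simply connected, the same holds for their based and free loop spaces. So for the first statement we may use the free loop space of $S^n$.

Its chains are quasi-isomorphic, as a mixed complex, to the Hochschild complex of $C_*(\Omega S^n)$ \cite{Go,BF}. The algebra $C_*(\Omega S^n)$ is quasi-isomorphic to the free algebra $\K[v]$ with $|v|=n-1$. The Hochschild complex of $\K[v]$ splits according to the number $k$ of letters $v$. For $k\ge1$ the $k$-th summand has homology spanned by $v^k$ and $v^{k-1}dv$, and $Bv^k=kv^{k-1}dv$; see \cite[Section 3.1]{Lo}.

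Let $\Theta$ correspond to the image under $\varphi$ of the family of great circles, parametrized by the unit tangent bundle of $S^n$. For fixed $x\in S^n$, the map $(w,\theta)\mapsto x\cos2\pi\theta+w\sin2\pi\theta$ from $S^{n-1}\times S^1$ to $S^n$ is generically two-to-one. The two preimages are exchanged by $(w,\theta)\mapsto(-w,-\theta)$, which preserves orientation because $n$ is odd. So this map has degree $\pm2$, and composing with $\varphi\times\varphi$ gives the claim.
\end{proof}

Each group $H_j(\Lambda)$ has dimension at most one, and $b_1$ is a multiple of $[M]$. The Gysin sequence gives the following.
\begin{itemize}
\item If $p\nmid k$, then $\HH(\mathcal P_k)$ is one-dimensional, in degree $k(n-1)$.
\item If $p\mid k$ and $k\ge1$, then $\HH(\mathcal P_k)$ is free on one even and one odd generator.
\item $\HH(\mathcal P_0)$ is free on one even generator.
\end{itemize}

\subsection{Resonance and uniform filling}
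For $z\in H_*(\Lambda)$ let $c(z)$ be the infimum of the levels $s$ such that $z$ comes from $\Lambda^s$. Since cycles have compact support, a non-zero class $z$ comes from $\Lambda^s$ exactly when $c(z)<s$. Fix $c_0$ such that the integral class $\Theta$ comes from $\Lambda^{c_0}$. \emph{The number $c_0$ does not depend on $p$.}

\begin{thm}\label{thm:filling}
The following statements hold.
\begin{enumerate}
\item The sequences $c(a_k)$ and $c(b_k)$ are non-decreasing.
\item There is $\kappa\in(0,c_0]$ such that $|c(a_k)-k\kappa|\le3c_0$ and $|c(b_k)-k\kappa|\le3c_0$ for all $k$.
\item There is $\beta<\infty$ such that, for all $s$, every class in $H_*(\Lambda^s)$ which vanishes in $\Lambda$ vanishes in $\Lambda^{s+\beta}$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: monotonicity.} Take $\omega=1\in H^0(\Lambda)$ and $r=0$. By Proposition \ref{prop:sphere}, the base-point map sends $D_1\Theta$ to $\pm2d^2[M]$. Hence $D_1\Theta=\pm2d^2[M]\neq0$ in $H_n(\Lambda)$. The class $1/\Theta$ has negative degree, so it vanishes. Proposition \ref{prop:leibniz} then gives
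\[
D_1(\Theta\bullet y)=\pm2d^2y\qquad\text{for all }y\in H_*(\Lambda).
\]
So the product with $\Theta$ sends $a_k$ and $b_k$ to non-zero multiples of $a_{k+1}$ and $b_{k+1}$. This is true for every $\eps$, and therefore
\[
c(a_k)\le c(a_{k+1})\le c(a_k)+c_0,\qquad c(b_k)\le c(b_{k+1})\le c(b_k)+c_0 .
\]
This proves (1).

For $k\ge1$ put $\Theta_k=b_{k+1}$, $t_k=c(\Theta_k)$ and $r_k=c(a_{k-1})$. Since $B$ preserves the sublevels, $c(b_k)\le c(a_k)$ when $p\nmid k$. One of $k$ and $k+1$ is prime to $p$, so the inequalities above give
\be\label{eq:gap}
t_k\le r_k+2c_0 .
\ee

\emph{Step 2: a left inverse.} Let $\omega_k$ be the cohomology class dual to $a_{k-1}$. It vanishes on $\Lambda^{r_k}$, and we lift it to $H^*(\Lambda,\Lambda^{r_k})$. Write $D^k=D_{\omega_k}$, so that $D^1=D_1$. This operation lowers degrees by $k(n-1)$.

We claim that $D^k\Theta_k=\lambda_k[M]$ in $H_n(\Lambda)$, with $\lambda_k\ne0$. For $k=1$ this is Step 1. For $k\ge2$ we have, in $H_*(\Lambda)$,
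\[
D^k(\Theta\bullet\Theta_{k-1})=\pm(D^k\Theta)\bullet\Theta_{k-1}\pm D_{\omega_k/\Theta}\Theta_{k-1}.
\]
The class $D^k\Theta$ has degree $1$ or negative degree, so it is zero. By Step 1, $\omega_k/\Theta$ is a non-zero multiple of $\omega_{k-1}$, and $\Theta\bullet\Theta_{k-1}$ is a non-zero multiple of $\Theta_k$. The claim follows by induction.

Represent $\Theta_k$ in $\Lambda^{t_k+\eps}$. By \eqref{eq:gap}, the class $e_k=D^k\Theta_k$ is then defined in $H_n(\Lambda^{2c_0+O(\eps)})$. The class $\omega_k/\Theta_k$ has degree $1-n<0$. So for every $x\in H_*(\Lambda^s)$,
\be\label{eq:left}
D^k(\Theta_k\bullet x)=\pm e_k\bullet x\qquad\text{in }\Lambda^{s+2c_0+O(\eps)} .
\ee

\emph{Step 3: resonance.} By \eqref{eq:left}, in $H_*(\Lambda)$ the product $\Theta_k\bullet\Theta_l$ is a non-zero multiple of $\Theta_{k+l}$, and $D^k\Theta_{k+l}$ is a non-zero multiple of $\Theta_l$. Letting $\eps\to0$, we get $t_{k+l}\le t_k+t_l$ and $t_l\le t_{k+l}-r_k$. Likewise $D^k\Theta_k\neq0$ gives $r_k\le t_k$. With \eqref{eq:gap} we obtain
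\[
t_k+t_l-2c_0\le t_{k+l}\le t_k+t_l .
\]
By Fekete's lemma $\kappa=\lim t_k/k$ exists, $\kappa\le t_1\le c_0$, and $k\kappa\le t_k\le k\kappa+2c_0$. Each $\Lambda^s$ lies in a sublevel of the riemannian energy with finite-dimensional homology. Hence $t_k\to\infty$, and so $\kappa>0$. Together with $t_k-2c_0\le r_k\le t_k$, this proves (2).

\emph{Step 4: filling.} Fix $\eps$ so small that all the errors $O(\eps)$ are less than $1$. Let $\beta_j\in[0,\infty]$ be the infimum of the constants for which (3) holds in degree $j$, so that $\beta_j=0$ for $j<0$. Choose $C_k\ge2c_0+1$ such that $e_k=\lambda_k[M]$ holds in $\Lambda^{C_k}$.

Let $x\in H_j(\Lambda^s)$ vanish in $\Lambda$, and suppose that $\omega_k/x=0$. Apply $D^k$ to the identity $\Theta_k\bullet x=\pm x\bullet\Theta_k$. By \eqref{eq:left} and Proposition \ref{prop:leibniz},
\[
\lambda_kx=\pm(D^kx)\bullet\Theta_k\qquad\text{in }\Lambda^{s+C_k+1}.
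\]
The class $D^kx$ is defined at level $s-r_k+1$ and vanishes in $\Lambda$. So it vanishes at level $s-r_k+2+\beta_{j-k(n-1)}$. Multiplying by $\Theta_k$ and using \eqref{eq:gap}, we see that
\be\label{eq:depth}
x\ \text{ vanishes at level }\ s+\beta_{j-k(n-1)}+C_k+3 .
\ee

For $k=1$ we have $r_1=0$. The class $\omega_1/x$ is then obtained by transposing the product with $x$ on $H_*(\Lambda)$, so it is always zero. By \eqref{eq:depth} and induction, every $\beta_j$ is finite.

In particular $\beta_n<\infty$. Applying this to $e_k-\lambda_k[M]$, we may take $C_k=2c_0+2+\beta_n$ for all $k$. Given $j>n$, choose $k\ge1$ with $2\le j-k(n-1)\le n$. Then $\omega_k/x$ has degree $k(n-1)+1-j<0$, so it is zero. Now \eqref{eq:depth} bounds $\beta_j$ independently of $j$, which proves (3).
\end{proof}

\section{Contact sub-riemannian manifolds}\label{sec:contact}

In this section $\Delta$ is a contact distribution. We assume that $\Delta=\ker\alpha$ for a global one-form $\alpha$, which can be arranged by passing to a double cover. We choose the riemannian extension for which the Reeb field $Z$ is a unit vector orthogonal to $\Delta$.

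\subsection{The regular part of the loop space}
The space $\Lambda$ is the zero set of the smooth map $\Phi:\Ls\to L^2(S^1)$ given by $\Phi(\gamma)=\alpha(\dot\gamma)$. Its differential is
\[
d_\gamma\Phi(\xi)=\frac{d}{dt}\alpha(\xi)+d\alpha(\xi,\dot\gamma).
\]
Let $\gamma\in\Lambda$ be non-constant. For a function $\psi$ we have $d_\gamma\Phi(\psi Z)=\dot\psi$. Since $d\alpha|_\Delta$ is non-degenerate, some horizontal field $\xi$ has $\int d\alpha(\xi,\dot\gamma)\ne0$. So $d_\gamma\Phi$ is onto, and $\Lambda\setminus M$ is a Hilbert submanifold of $\Ls$; compare \cite[Proposition 18]{LM}. We give it the metric induced by the usual complete metric of $\Ls$. Rotations and reversal are isometries, and the sets $\{J\ge c\}$ with $c>0$ are complete.

Extend $J$ to $\Ls$ as the riemannian energy. A loop $\gamma\in\Lambda\setminus M$ is critical for $J|_\Lambda$ exactly when there is $h\in L^2(S^1)$ with
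\be\label{eq:lagrange}
d_\gamma J(\xi)=\int_0^1h\,d_\gamma\Phi(\xi)\,dt\qquad\text{for all }\xi\in T_\gamma\Ls .
\ee
This equation says that $\langle\dot\gamma,\cdot\rangle-h\alpha$ is a periodic trajectory of the sub-riemannian Hamiltonian field on $T^*M$. Then $\gamma$ is a smooth closed geodesic \cite[Proposition 15]{LM}.

Conversely, a contact distribution has no non-constant abnormal curves. So every short arc of a closed geodesic has a Hamiltonian lift \cite{ABB}. This lift is unique, because $d_\gamma\Phi$ is onto over any arc. The local lifts therefore fit together, and \emph{the critical points of $J$ on $\Lambda\setminus M$ are exactly the closed geodesics}.

A closed geodesic is \emph{prime} if it is not a proper iterate. Closed geodesics are immersions, so each is an iterate of a prime one. None is a rotation of its own reverse, since its velocity would then vanish at a fixed point of a reflection of $S^1$.

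\begin{lemma}\label{lem:images}
Two prime closed geodesics with the same image differ by a rotation and possibly by reversal. If $M$ has finitely many geometrically distinct closed geodesics, so does every finite cover of $M$. Neither statement requires $\alpha$ to be globally defined.
\end{lemma}

\begin{proof}
Parametrize the two geodesics by arc length, and cover the first by finitely many compact embedded arcs. By Baire's theorem the second maps some interval into one of these arcs. After a translation of time, and possibly a reversal, the two curves agree on an interval. Their Hamiltonian lifts agree there, hence everywhere. For the second statement, closed geodesics of the cover project to closed geodesics, and a parametrized geodesic has finitely many lifts to the cover.
\end{proof}

\subsection{Dilations and the Palais--Smale property}
The next lemma is an intrinsic form of the scaling used in \cite{LM} near a constant loop.

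\begin{lemma}\label{lem:dilation}
There are vector fields $V_x$ on $M$, depending smoothly on $x\in M$, with the following properties.
\begin{enumerate}
\item The flow of $V_x$ preserves $\Delta$, and $V_x(x)=0$.
\item The linearization of $V_x$ at $x$ is the identity on $\Delta_x$ and twice the identity on $T_xM/\Delta_x$.
\end{enumerate}
Moreover there is $\delta>0$ such that every horizontal loop $\gamma$ in the riemannian ball $B(x,\delta)$ satisfies $d_\gamma J(V_x\circ\gamma)\ge J(\gamma)$.
\end{lemma}

\begin{proof}
A Darboux chart identifies an open subset of $M$ with an open subset of the Heisenberg group. For $x$ in this set, the generator of the dilations centered at $x$ satisfies (1) and (2). Contact vector fields $V$ correspond bijectively to the functions $\alpha(V)$. Cutting off this function extends the generator to $M$ without changing it near $x$. Conditions (1) and (2) are convex, so a partition of unity in the variable $x$ gives a global family.

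By (2) and compactness there is $\delta>0$ such that $\langle\nabla_vV_x,v\rangle\ge\frac12|v|^2$ for all $y\in B(x,\delta)$ and $v\in\Delta_y$. Since $d_\gamma J(V_x\circ\gamma)=\int\langle\nabla_{\dot\gamma}V_x,\dot\gamma\rangle$, the last statement follows.
\end{proof}

Fix an isometric embedding of the riemannian manifold $M$ in a Euclidean space.

\begin{cor}\label{cor:short}
For small $s>0$ the set $\Lambda^s$ contains no closed geodesic, and it has an $S^1$-equivariant deformation retraction onto $M$.
\end{cor}

\begin{proof}
The first statement follows from Lemma \ref{lem:dilation}, because $V_x\circ\gamma$ is tangent to $\Lambda$.

For a short loop $\gamma$, let $x$ be the point of $M$ nearest to the Euclidean mean of $\gamma$. It depends continuously on $\gamma$ and is invariant under rotations. The linearization of $V_x$ at $x$ has eigenvalues $1$ and $2$, so $x$ attracts the flow of $-V_x$, uniformly in $x$. Apply this flow to $\gamma$. If $s$ is small, the loop stays horizontal, remains in $B(x,\delta)$ and converges uniformly to $x$. Its energy decreases exponentially. So the homotopy extends continuously to infinite time.
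\end{proof}

The following is \cite[Theorem 19]{LM} at positive levels. We include a proof for the invariant metric chosen above.

\begin{thm}\label{thm:PS}
Let $\gamma_j\in\Lambda\setminus M$ satisfy $J(\gamma_j)\to c>0$ and $\|\nabla(J|_\Lambda)(\gamma_j)\|\to0$. Then a subsequence converges in $W^{1,2}$.
\end{thm}

\begin{proof}
We may assume that $\gamma_j$ converges weakly and uniformly to a horizontal loop $\gamma$. Suppose that $\gamma$ is a constant $x$. Then the fields $V_x\circ\gamma_j$ are tangent to $\Lambda$ and bounded, and $dJ(V_x\circ\gamma_j)\ge J(\gamma_j)$ for large $j$. This contradicts the hypotheses, so $\gamma$ is non-constant.

Splitting the gradient of $J$ into its tangent and normal parts, we find $h_j\in L^2(S^1)$ such that
\be\label{eq:almost}
d_{\gamma_j}J(\xi)-\int h_j\,d_{\gamma_j}\Phi(\xi)=o(1)\|\xi\|,\qquad \xi\in T_{\gamma_j}\Ls .
\ee
We test this relation with three kinds of fields.

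First take $\xi=\psi Z$. We see that $\dot h_j$ is the sum of $-\langle\nabla_{\dot\gamma_j}Z,\dot\gamma_j\rangle$, which is bounded in $L^1$, and of a sequence tending to zero in $W^{-1,2}$. The inclusion $L^1\subset W^{-1,2}$ is compact. So $h_j$ minus its mean is precompact in $L^2$.

Next choose a smooth time-dependent horizontal field $Y$ with $\int d\alpha(Y,\dot\gamma)\ne0$, and take $\xi(t)=Y(t,\gamma_j(t))$. This shows that the means of the $h_j$ are bounded. So we may assume that $h_j$ converges in $L^2$.

Finally let $\xi_j$ be the orthogonal projection of $\gamma_j-\gamma$ onto $T_{\gamma_j}M$. It is bounded in $W^{1,2}$ and tends to zero uniformly. Hence $d_{\gamma_j}\Phi(\xi_j)\to0$ weakly in $L^2$, and \eqref{eq:almost} gives $d_{\gamma_j}J(\xi_j)\to0$. But
\[
d_{\gamma_j}J(\xi_j)=\int\langle\dot\gamma_j-\dot\gamma,\dot\gamma_j\rangle+o(1).
\]
Thus $\|\dot\gamma_j\|_{L^2}\to\|\dot\gamma\|_{L^2}$, and the convergence is strong.
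\end{proof}

The usual deformation lemmas \cite[Chapter I]{Ch} now hold at all positive levels, equivariantly.

\subsection{Iterated geodesics}\label{sec:iterates}
\emph{In Sections \ref{sec:iterates} and \ref{sec:smith} we assume that $M$ has only finitely many geometrically distinct closed geodesics.} Let $\gamma_1,\dots,\gamma_m$ be prime representatives, with lengths $\ell_1,\dots,\ell_m$. By Lemma \ref{lem:images}, the critical set consists of the circles $S^1\cdot\gamma_i^k$ and their reverses. The critical levels of $L$ are the numbers $k\ell_i$. For a critical level $c$ and small $\eta>0$, let
\[
W_c=C_*(\Lambda^{c+\eta},\Lambda^{c-\eta}).
\]

\begin{prop}\label{prop:local}
The following statements hold.
\begin{enumerate}
\item There is $A$ such that $\dim H_*(W_c)\le A$ for all $c$ and all fields $\K$.
\item The Betti numbers of $\Lambda$ are bounded in degrees greater than $3n$.
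\item If $\K=\mathbb F_p$ and $c/p$ is not a critical level, then $u\,\HH(W_c)=0$, and $\HH(W_c)$ has even dimension in each degree.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S$ be a critical circle at level $c$, consisting of $k$-fold iterates of a prime geodesic. An invariant tubular neighborhood of $S$ has the form $S^1\times_{\Z_k}N$, where $N$ is a normal slice centered at a point $o\in S$. Put $N_c=N\cap\{L\le c\}$. By deformation and excision, $W_c$ is equivariantly quasi-isomorphic to the sum, over the circles at level $c$, of the chains of the pairs
\be\label{eq:localpair}
S^1\times_{\Z_k}(N_c,N_c\setminus\{o\});
\ee
see \cite{GM2} and \cite[Section I.7]{Ch}. There are at most $2m$ such circles.

For (1) and (2) we check that the argument of Gromoll and Meyer applies. Let $\gamma$ be prime, with multiplier $h$ as in \eqref{eq:lagrange}. The Hessian of $J|_\Lambda$ at $\gamma$ is the restriction to $\ker d_\gamma\Phi$ of the Hessian of $J-\int h\Phi$. It is $\int|\nabla\xi|^2$ plus terms containing at most one derivative of $\xi$. So it is the identity plus a compact operator.

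After rescaling time, the Hessian at $\gamma^k$ is a positive multiple of the same integral over $[0,k]$. It is taken on the $k$-periodic fields satisfying the same pointwise constraint. Its null vectors are the projections of the $k$-periodic solutions of the linearized Hamiltonian system. These solutions form $\ker(T^k-1)$, where $T$ is the $2n\times2n$ monodromy matrix. In particular the nullity is at most $2n$.

Let $i_k$ be the index on the constrained fields on $[0,k]$ which vanish at both ends. Vanishing at a given time is a condition of codimension at most $n$. Hence
\[
i_k\le\operatorname{ind}(\gamma^k)\le i_k+n,\qquad i_k+i_l\le i_{k+l}\le i_k+i_l+n .
\]
By Fekete's lemma there is $\hat\imath\ge0$ with $|\operatorname{ind}(\gamma^k)-k\hat\imath|\le n$.

We use the following facts from \cite{GM1}. The homology of $(N_c,N_c\setminus\{o\})$ is, up to a shift by the index, the local homology of a \emph{characteristic submanifold} tangent to the null space. It is finitely generated over $\Z$. A characteristic submanifold can be found inside any closed submanifold to which the gradient is tangent and whose tangent space at $o$ contains the null space.

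Let $k_0$ be a common multiple of the orders of the roots of unity among the eigenvalues of $T$, and put $l=\gcd(k,k_0)$. Then $\ker(T^k-1)=\ker(T^l-1)$. So the null space at $\gamma^k$ is tangent to the fixed set of $\Z_{k/l}$. The gradient is tangent to this fixed set, which is the image of the $(k/l)$-fold iteration. Thus the slices at $\gamma^k$ and $\gamma^l$ have the same local homology up to a shift.

Only finitely many values of $l$ occur. The pair \eqref{eq:localpair} fibers over a circle, so the dimension of its homology is at most twice that of the slice. This proves (1).

The homology of \eqref{eq:localpair} lies in degrees between $k\hat\imath-n$ and $k\hat\imath+3n$. If $\hat\imath=0$, it does not reach the degrees greater than $3n$. If $\hat\imath>0$, a bounded number of iterates contribute to each degree. The Morse inequalities and Corollary \ref{cor:short} give (2).

Under the hypothesis of (3), no circle at level $c$ has $k$ divisible by $p$. The equivariant cohomology of \eqref{eq:localpair} is the $\Z_k$-equivariant cohomology of the slice. The action of $u$ on it factors through $H^*(B\Z_k;\K)=\K$, so it is zero. Reversal permutes the circles at level $c$ without fixing any, and it identifies their equivariant cohomology groups. This proves (3).
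\end{proof}

\begin{cor}\label{cor:sphere}
If $M$ is simply connected, then it is a rational homology sphere.
\end{cor}

\begin{proof}
By \cite{VS}, the rational Betti numbers of $\Ls$ are unbounded unless $H^*(M;\mathbb Q)$ is generated by one element. So Proposition \ref{prop:local}(2) and \cite[Theorem 10]{LM} show that there is one generator. As $n$ is odd, this generator has odd degree, and its square is zero.
\end{proof}

\subsection{A Smith inequality}\label{sec:smith}
Let $\K=\mathbb F_p$ with $p$ odd. We abbreviate $\HH(C_*(X))$ to $\HH(X)$.

\begin{lemma}\label{lem:localization}
If $ps$ is not a critical level, there is a map of graded $\K[u]$-modules
\[
\HH(\Lambda^{ps})\to H^*(\Lambda^s)\otimes\K[u]
\]
which is an isomorphism in all high degrees and commutes with inclusions of sublevels.
\end{lemma}

\begin{proof}
The fixed set $Y$ of $\Z_p$ in $\Lambda^{ps}$ is identified with $\Lambda^s$ by the $p$-fold iteration.

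We first show that $\Lambda^{ps}$ has the equivariant homotopy type of a finite $\Z_p$-complex. Near each critical circle, the equivariant splitting lemma writes $J$ as a non-degenerate quadratic form in variables $x_\pm$, plus a function on a finite-dimensional $\Z_p$-manifold. Replace this function near the circle by a $C^2$-close invariant Morse function \cite{Wa}, and cut off the change in the variables $x_\pm$. The perturbed energy has the same sublevel $\Lambda^{ps}$ and still satisfies the Palais--Smale condition. At positive levels in $\Lambda^{ps}$ it has finitely many critical points, all non-degenerate and of finite index. By Corollary \ref{cor:short} and equivariant Morse theory \cite{Wa}, $\Lambda^{ps}$ is obtained from $M$ by attaching finitely many orbits of discs in finite-dimensional representations.

The cells outside the fixed set are free. Hence $H^*_{\Z_p}(\Lambda^{ps},Y)$ vanishes in high degrees.

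For any $S^1$-pair, the Borel construction of $\Z_p$ is a circle bundle over that of $S^1$, with Euler class $pu=0$. So $H^*_{S^1}$ injects into $H^*_{\Z_p}$, and their Poincar\'e series differ by the factor $1+q$. In particular $\HH(\Lambda^{ps})\to\HH(Y)$ is an isomorphism in high degrees.

Now consider the natural $\K[u]$-linear map
\[
\HH(Y)\to H^*_{\Z_p}(Y)=H^*(Y)\otimes H^*(B\Z_p)\to H^*(Y)\otimes\K[u],
\]
where the last arrow kills the odd part of $H^*(B\Z_p)$. Modulo $u$ it is injective, by the Gysin sequence. Its target is torsion-free, so it is injective by induction on the degree. Source and target have the same Poincar\'e series, so it is an isomorphism.
\end{proof}

Assume now that $M$ is simply connected. By Corollary \ref{cor:sphere} we are in the setting of Section \ref{sec:sphere}. We take $p\nmid2d$, and $\kappa,\beta$ as in Theorem \ref{thm:filling}. Let
\[
\Sigma=\kappa\N\cup\ell_1\N\cup\dots\cup\ell_m\N\subset(0,\infty).
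\]
This is a discrete set, and $p\Sigma\subset\Sigma$.

Let $Q_k$ be the truncation of $C=C_*(\Lambda)$ at the degree $j=k(n-1)+1$, that is, its quotient by $\partial C_{j+1}\oplus C_{>j}$. Since $B$ raises degrees, $Q_k$ is a mixed complex. By Proposition \ref{prop:sphere} it is quasi-isomorphic to $\mathcal P_0\oplus\dots\oplus\mathcal P_k$, and the kernel of $Q_k\to Q_{k-1}$ is quasi-isomorphic to $\mathcal P_k$. For $s\notin\Sigma$ we put $k(s)=\lfloor s/\kappa\rfloor$, and we define
\[
R(s)=\operatorname{cone}\big(C_*(\Lambda^s)\to Q_{k(s)}\big),\qquad \rho(s)=\dim H_*(R(s)).
\]
The function $\rho$ is constant on the components of $(0,\infty)\setminus\Sigma$.

\begin{thm}\label{thm:smith}
The function $\rho$ is bounded. If $ps\notin\Sigma$, then
\[
\rho(s)\le\rk\HH(R(ps))\le\rho(ps).
\]
\end{thm}

\begin{proof}
We use the signs $+$ and $-$ for even and odd degrees. Let $N^\pm$ be the dimensions of the even and odd homology of $\Lambda^s$, and let $E^\pm$ be the dimensions of their images in $H_*(\Lambda)$. The corresponding dimensions for $Q_{k(s)}$ are $I^+=k(s)+1$ and $I^-=k(s)$.

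The classes $a_k$ are even and the classes $b_k$ are odd. By Theorem \ref{thm:filling}(1), the image of $H_*(\Lambda^s)$ is spanned by an initial segment of each of the two sequences. So the map to $H_*(Q_{k(s)})$ has rank $\min(E^\pm,I^\pm)$ in each parity, and
\be\label{eq:rho}
\rho(s)=\sum_\pm\big(N^\pm+I^\pm-2\min(E^\pm,I^\pm)\big)=\sum_\pm\big(N^\pm-E^\pm+|E^\pm-I^\pm|\big).
\ee
The terms $|E^\pm-I^\pm|$ are bounded by Theorem \ref{thm:filling}(2). By Theorem \ref{thm:filling}(3), the terms $N^\pm-E^\pm$ are at most $\dim H_*(\Lambda^{s'},\Lambda^s)$, for a non-critical $s'\in(s+\beta,s+\beta+1)$. The interval $(s,s')$ contains a bounded number of critical levels. So this dimension is bounded, by Proposition \ref{prop:local}(1). Hence $\rho$ is bounded.

The second inequality of the statement is \eqref{eq:rank}. For the first, consider the map
\be\label{eq:restriction}
\HH(Q_{k(ps)})\to\HH(\Lambda^{ps}).
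\ee
Only the summands $\mathcal P_k$ with $p\mid k$ contribute to the rank of the source. Since $\lfloor k(ps)/p\rfloor=k(s)$, its even and odd parts have ranks $I^\pm$. By Lemma \ref{lem:localization}, the even and odd parts of the target have ranks $N^\pm$.

The map \eqref{eq:restriction} factors through $\HH(\Lambda^{ps'})$, where we take $s'>s+\beta$ with $ps'$ non-critical. Modulo torsion, Lemma \ref{lem:localization} identifies $\HH(\Lambda^{ps'})\to\HH(\Lambda^{ps})$ with the restriction $H^*(\Lambda^{s'})\to H^*(\Lambda^s)$ tensored with $\K[u]$. This restriction has ranks $E^\pm$. Thus \eqref{eq:restriction} has rank at most $\min(E^\pm,I^\pm)$ in each parity.

The rank of $\HH(R(ps))$ is the sum of the ranks of the kernel and the cokernel of \eqref{eq:restriction}. By \eqref{eq:rho} it is at least $\rho(s)$.
\end{proof}

\subsection{Reversal and the existence of infinitely many closed geodesics}

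\begin{thm}\label{thm:main}
Let $M$ be a compact, connected contact sub-riemannian manifold of dimension $n\ge5$ with finite fundamental group. Then $M$ has infinitely many geometrically distinct closed geodesics.
\end{thm}

\begin{proof}
Suppose not. By Lemma \ref{lem:images} we may pass to the universal cover, and then all of Section \ref{sec:smith} applies. Put $\nu=\sum_i1/\ell_i$. The numbers $A$, $c_0$, $d$ and $\nu$ do not depend on the coefficients. So we can fix a prime $p\nmid2d$ with
\be\label{eq:p}
p>(A+4)(1+c_0\nu).
\ee

\emph{Step 1: long intervals of equality.} The bounded integer-valued function $\rho$ attains its maximum $\rho_*$ on some open interval $I$ disjoint from $\Sigma$. Let $j\ge1$ and $s\in p^jI\setminus\Sigma$. None of the numbers $s/p^i$ lies in $\Sigma$, so Theorem \ref{thm:smith} gives
\[
\rho_*\ge\rho(s)\ge\rk\HH(R(s))\ge\rho(s/p)\ge\dots\ge\rho(s/p^j)=\rho_* .
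\]
By \eqref{eq:rank}, the module $\HH(R(s))$ is free. Its Poincar\'e series is $P_s(q)/(1-q^2)$, where $P_s$ is the Poincar\'e polynomial of $H_*(R(s))$, and $P_s(1)=\rho_*$.

\emph{Step 2: crossing one level.} Let $c\in\Sigma\cap p^jI$, and let $s_-<c<s_+$ be close to $c$. Put
\[
R_\pm=R(s_\pm),\qquad R_0=\operatorname{cone}\big(C_*(\Lambda^{s_-})\to Q_{k(s_+)}\big).
\]
Let $W=W_c$ if $c$ is a critical level, and $W=0$ otherwise. Let $\mathcal P=\mathcal P_k$ if $c=k\kappa$, and $\mathcal P=0$ if $c\notin\kappa\N$. The natural maps $R_0\to R_\pm$ give exact sequences
\begin{gather*}
\cdots\to\HH^i(R_+)\to\HH^i(R_0)\to\HH^i(W)\to\HH^{i+1}(R_+)\to\cdots,\\
\cdots\to\HH^i(R_-)\to\HH^i(R_0)\to\HH^i(\mathcal P)\to\HH^{i+1}(R_-)\to\cdots,
\end{gather*}
and similar sequences in ordinary cohomology. The ordinary sequences show that, for every $c$, the polynomial $P_{s_+}-P_{s_-}$ has at most $A+2$ non-zero coefficients.

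Suppose now that $c\notin p\Sigma$. By Proposition \ref{prop:local}(3), $\HH(W)$ is killed by $u$, and its Poincar\'e polynomial $w$ has even coefficients. The module $\HH(\mathcal P)$ is also killed by $u$. Its Poincar\'e polynomial $v$ is $q^{k(n-1)}$ if $c=k\kappa$, and zero otherwise.

The modules $\HH(R_\pm)$ are free, so the connecting maps in both sequences vanish. Computing the Poincar\'e series of $\HH(R_0)$ in two ways, we find
\[
\frac{P_{s_+}}{1-q^2}+w=\frac{P_{s_-}}{1-q^2}+v .
\]
Therefore, for $c\notin p\Sigma$,
\be\label{eq:parity}
P_{s_+}-P_{s_-}\equiv(1+q^2)\,v\pmod2 .
\ee

\emph{Step 3: counting.} Take $s_0<s_1$ in $p^jI\setminus\Sigma$, and put $\ell=s_1-s_0$. Let $X$ be the number of points of $p\Sigma$ in $(s_0,s_1)$. Since $\kappa\le c_0$,
\be\label{eq:X}
X\le\frac\ell p\Big(\frac1\kappa+\nu\Big)+m+1\le\frac\ell\kappa\cdot\frac{1+c_0\nu}{p}+m+1 .
\ee
Let $G$ be the set of integers $k$ with $k\kappa\in(s_0,s_1)\setminus p\Sigma$. It has at least $\ell/\kappa-1-X$ elements.

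Add the changes of $P_s$ over all the points of $\Sigma$ in $(s_0,s_1)$. By \eqref{eq:parity}, the polynomial
\be\label{eq:sum}
\sum_{k\in G}\big(q^{k(n-1)}+q^{k(n-1)+2}\big)
\ee
is congruent modulo two to $P_{s_1}-P_{s_0}$ plus the $X$ changes at the points of $p\Sigma$. So it has at most $2\rho_*+(A+2)X$ odd coefficients. On the other hand $n-1\ge4$, so all the exponents in \eqref{eq:sum} are distinct. Hence
\[
2\Big(\frac\ell\kappa-1-X\Big)\le2\rho_*+(A+2)X .
\]
By \eqref{eq:p} and \eqref{eq:X} this gives
\[
\frac\ell\kappa\le2\rho_*+2+(A+4)(m+1).
\]
The right-hand side does not depend on $j$, whereas the intervals $p^jI$ are arbitrarily long. This is a contradiction.
\end{proof}

\begin{remark}
For $n=3$ consecutive terms of \eqref{eq:sum} cancel modulo two. This is the only place where we used $n\ge5$.
\end{remark}

\subsection{Infinite fundamental groups}
The second half of the next proof is a version of the argument of \cite{BH}.

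\begin{thm}\label{thm:infinite}
Let $M$ be a compact, connected contact sub-riemannian manifold with finitely many geometrically distinct closed geodesics. Then $\pi_1(M)$ is the union of the conjugates of finitely many cyclic subgroups, and it does not contain $\Z$ with finite index.
\end{thm}

\begin{proof}
Every non-trivial free homotopy class contains a closed geodesic \cite[Theorem 16]{LM}. This geodesic is an iterate of one of finitely many prime ones, which proves the first statement.

Suppose that $\pi_1(M)$ contains $\Z$ with finite index. By Lemma \ref{lem:images} we may assume that $\pi_1(M)=\Z$, with generator $t$, and that $\Delta=\ker\alpha$. As $n\ge3$, the manifold $M$ is not homotopy equivalent to a circle. Let $\pi=\pi_j(M)$, with $j\ge2$, be its first non-zero higher homotopy group.

The group $\pi$ is the $j$-th homology of the universal cover, so it is a finitely generated $\Z[t,t^{-1}]$-module. Hence it has a simple quotient, which is a finite field. After passing to a further finite cover, $t$ acts trivially on this quotient. Choose $z\in\pi$ with non-zero image in it. Then $z\notin(1-t^p)\pi$ for every $p$.

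Let $\Lambda_p$ be the component of loops of degree $p$, where $p$ is a large prime. Every closed geodesic in $\Lambda_p$ is the $p$-th iterate of a prime geodesic of degree one. Let $\gamma$ be a shortest geodesic of degree one, and let $\ell$ be its length. There is $\eta>0$, independent of $p$, such that the minimum of $L$ on $\Lambda_p$ is $p\ell$ and all other critical levels in $\Lambda_p$ exceed $p(\ell+\eta)$.

The space of horizontal loops based at $\gamma(0)$ is homotopy equivalent to the ordinary based loop space \cite[Theorem 5]{BL}. So $z$ is represented by a map from $S^{j-1}$ to this space. Concatenating with $\gamma^p$, we get a map $F:S^{j-1}\to\Lambda_p$ with $L\circ F\le p\ell+C$, where $C$ does not depend on $p$.

For $p>C/\eta$, the gradient flow pushes $F$ into a tubular neighborhood of one of the minimal circles $S$. So $F$ is homotopic to a map into $S$. If $j\ge3$, then $F$ is null-homotopic. The same holds if $j=2$, because the base-point map is constant on $F$ and is injective on $\pi_1(S)$.

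However, in the homotopy sequence of the base-point fibration of $\Lambda_p$, the kernel of the map from $\pi$ to $\pi_{j-1}(\Lambda_p)$ is $(1-t^p)\pi$. Since $z$ is not in this kernel, $F$ is not null-homotopic. This is a contradiction.
\end{proof}

\end{document}
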